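\documentclass[11pt,a4paper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,algoruled]{algorithm2e}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\OPT}{\textnormal{OPT}}
\newcommand{\LP}{\textnormal{LP}}
\newcommand{\poly}{\textnormal{poly}}
\newcommand{\spn}{\textnormal{span}}

\title{An Asymptotic EPTAS for Bin Packing with Matroid Intersection}
\author{Claude}
\date{Autonomous unpublished manuscript}

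\begin{document}
\maketitle

\begin{abstract}
We study {\em bin packing with matroid intersection}. Items with sizes must be packed in as few unit bins as possible, and the content of each bin must be independent in two given matroids. This is the covering counterpart of budgeted matroid independent set and budgeted matroid intersection. It contains both classic bin packing and matroid intersection coloring.

We give a deterministic algorithm that uses $(1+\eps)\OPT+2^{\poly(1/\eps)}$ bins and runs in time $2^{\poly(1/\eps)}$ times a polynomial in the input size, for any two matroids given by membership oracles. It yields a polynomial-time algorithm with additive error $O(\OPT/\log^{1/21}\OPT)$. This improves the known error even for a single partition matroid, where the saving was a power of $\log\log\OPT$. The bound is optimal up to the exponent of the logarithm: for any $\gamma>2$, no randomized polynomial-time algorithm achieves error $O(\OPT/\log^{\gamma}\OPT)$ in the oracle model, even with one matroid.

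The algorithm rounds the configuration linear program. Its key idea is to partition the items that dominate the bins into a bounded number of {\em generic} sets, whose members can stand in for one another in both matroids at once.
\end{abstract}

\section{Introduction}
\label{sec:intro}

In the {\em bin packing with matroid intersection (BPMI)} problem we are given a set $E$ of $n$ items, a size function $s:E\to[0,1]$, and membership oracles for two loopless matroids $\cM_1=(E,\cI_1)$ and $\cM_2=(E,\cI_2)$. A {\em configuration} is a set $S\in\cI_1\cap\cI_2$ with $s(S)=\sum_{e\in S}s(e)\le 1$. A {\em packing} is a partition of $E$ into configurations, called {\em bins}. The goal is to minimize the number of bins. For example, the bins may be required to be forests in a graph, or matchings in a bipartite multigraph.

Finding a single configuration of maximum profit is {\em budgeted matroid intersection}. With one matroid it is {\em budgeted matroid independent set}. Doron-Arad, Kulik and Shachnai gave efficient polynomial-time approximation schemes (EPTASs) for both problems~\cite{DKS23a,DKS23b}, and then ruled out fully polynomial schemes in the oracle model~\cite{DKS24}. These two problems are the separation problems for the dual of the {\em configuration LP}
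\begin{equation}
\label{eq:LP}
\min\Big\{\sum_{S} z_S~\Big|~\sum_{S\ni e}z_S=1~~\forall e\in E,\quad z\ge 0\Big\},
\end{equation}
which has a variable for each configuration $S$. Their schemes therefore solve \eqref{eq:LP} to any fixed accuracy. We ask whether its solutions can be rounded with negligible loss, that is, whether the approximability of one bin extends to any number of bins.

Without matroids the answer is positive. Bin packing has an asymptotic approximation scheme~\cite{FL81}, and can be solved with additive error $O(\log^2\OPT)$~\cite{KK82} and even $O(\log\OPT)$~\cite{HR17}. For one {\em partition} matroid, Doron-Arad, Kulik and Shachnai~\cite{DKS22} obtained the error $O(\OPT/(\log\log\OPT)^{1/17})$. For one general matroid, the weighted equitability theorem of B\'erczi, Liu, Reis and Tarnawski~\cite{BLRT26} balances the bins up to the largest item size. This does not give an approximation scheme when large items are present.

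When all sizes are zero, the case of one matroid is solved exactly by Edmonds' partition theorem~\cite{E65}, and the case of two is {\em matroid intersection coloring}. Let $\chi$ be the least number such that each of the two matroids can be partitioned into $\chi$ independent sets. Aharoni and Berger~\cite{AB06} proved that $2\chi$ common independent sets suffice. Arndt, Moseley, Pruhs, Swamy and Zlatin~\cite{AMPSZ26} achieved this bound in polynomial time. They also gave a randomized algorithm that uses $(1+\eps)\chi$ sets when $\chi=\Omega(\eps^{-5}\log n)$.

Our main result is an asymptotic EPTAS for BPMI, with no assumption on the matroids, the sizes, or the relation between $n$ and the optimum. For an instance $\cK=(E,\cI_1,\cI_2,s)$, let $|\cK|$ be its encoding length, $\OPT$ the minimum number of bins, and $\LP\le\OPT$ the value of \eqref{eq:LP}.

\begin{theorem}
\label{thm:main}
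There is a deterministic algorithm that, given a BPMI instance $\cK$ and $0<\eps<\frac12$, returns in time $2^{O(\eps^{-7}\log\frac1\eps)}\cdot\poly(|\cK|)$ a packing in at most
$$(1+\eps)\cdot\LP+2^{O(\eps^{-20}\log\frac1\eps)}$$
bins. Consequently, a packing in $\OPT+O\big(\OPT/\log^{1/21}\OPT\big)$ bins can be found in polynomial time.
\end{theorem}

In contrast to classic bin packing, no polynomial-time algorithm can save more than a power of the logarithm in the error term.

\begin{theorem}
\label{thm:lower}
For any $\gamma>2$, there is no randomized polynomial-time algorithm in the oracle model that returns, with probability at least $\frac12$, a packing in $\OPT+O(\OPT/\log^{\gamma}\OPT)$ bins. This holds even if $\cM_1=\cM_2$.
\end{theorem}

Thus, the best additive error achievable in polynomial time is $\OPT/\log^{\Theta(1)}\OPT$, both for one matroid and for two.

\medskip
\noindent{\bf Main Technique.} Classic schemes round the sizes of the large items and treat items of equal rounded size as interchangeable. Under a matroid constraint they are not interchangeable, and a bounded number of classes cannot record how the large items interact with all the small ones.

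We record only their interaction with {\em bounded} sets. A set of items is {\em generic} if, in both matroids, every flat of bounded rank contains either all of the set or a tiny fraction of it. Almost all the relevant large items can be partitioned into $2^{\poly(1/\eps)}$ generic sets. Each bin receives {\em slots} for items of these sets. The small items that are compatible with given slots are the common independent sets of two derived matroids, so we can pack the small items first.

We then fill the slots. Genericity lets us protect any bounded set of small items in the bin, but a few unprotected items may have to be evicted. The evicted items could be very costly to repack; for instance, they might all be parallel. We prevent this by showing that, at any moment, the dense part of the evicted set has bounded rank. Protecting a bounded set therefore keeps the next evictions away from it.

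To pack the small items we repeatedly remove a batch of common independent sets, as in~\cite{AMPSZ26}. Their union bound over flats needs $\Omega(\log n)$ bins and is not available to us. We use a deterministic rounding instead. It combines the Beck--Fiala argument~\cite{BF81} with the iterated refinement of Linhares, Olver, Swamy and Zenklusen~\cite{LOSZ20}; see~\cite{BLRT26} for a related rounding of matroid bases. As in~\cite{BBGS11,CVZ11}, the rounding cuts long alternating paths, but it postpones the choice of the cut points to the end.

\medskip
\noindent{\bf Organization.} Section~\ref{sec:prelim} collects the notation and tools. Section~\ref{sec:alg} describes the scheme and proves Theorem~\ref{thm:main}. Section~\ref{sec:round} proves the correctness of its two rounding subroutines, \textsf{Select} and \textsf{PackSmall}. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}, and Section~\ref{sec:discussion} lists open problems. The appendix shows how to solve \eqref{eq:LP} within the required time.

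\section{Preliminaries}
\label{sec:prelim}

We write $[k]=\{1,\ldots,k\}$, $A+e=A\cup\{e\}$ and $A-e=A\setminus\{e\}$. The indicator vector of $A$ is $\one_A$, and $\one$ is the all-ones vector. For vectors $y$ and $w$, let $y(A)=\sum_{e\in A}y_e$, and let $w\circ y$ be their coordinatewise product. All numbers in the input are rational.

\subsection{Matroids}

We use standard facts from~\cite{S03}. For a matroid $\cN$, we denote by $r_\cN$ its rank function, by $\cN|F$ its restriction to $F$, and by $\cN/F$ its contraction by $F$. The {\em span} of $A$ is the set of all $e$ with $r_\cN(A+e)=r_\cN(A)$. A {\em flat} is a set that equals its span. For $\cM_i$ we write $r_i$ and $\spn_i$. The matroid polytope is $P_\cN=\{y\ge0\mid y(A)\le r_\cN(A)~\forall A\}$.

Let $(E_v)_{v\in V}$ be subsets of the ground set of $\cN$. Call $V'\subseteq V$ independent if the sets $(E_v)_{v\in V'}$ have distinct representatives that form an independent set of $\cN$. By Rado's theorem this defines a matroid on $V$, the {\em induced matroid}. Matroid intersection tests independence in it, and finds the representatives, in polynomial time.

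\subsection{Density}

Let $\cN$ be a loopless matroid on $U$. The {\em density} of $y\in\mathbb{R}^U_{\ge0}$ is
$$\rho_\cN(y)=\max_{\emptyset\ne A\subseteq U}\frac{y(A)}{r_\cN(A)}.$$
It is computable by submodular minimization. Density is monotone, homogeneous and subadditive. It is at most $y(U)$, and it is at most $1$ on the indicator vector of an independent set. If $\cN$ has rank one then $\rho_\cN(y)=y(U)$, so a bound on a sum is a special case of a bound on a density.

\begin{observation}
\label{ob:split}
We have $\rho_\cN(y)\le\lambda$ if and only if $y(F)\le\lambda\cdot r_\cN(F)$ for all flats $F$. Moreover, for any flat $F$, the matroids $\cN|F$ and $\cN/F$ are loopless and the following hold.
\begin{enumerate}
\item If the restrictions of $y$ have density at most $\lambda$ in $\cN|F$ and in $\cN/F$, then $\rho_\cN(y)\le\lambda$.
\item If $\rho_\cN(y)\le\lambda$ and $y(F)=\lambda\cdot r_\cN(F)$, then both restrictions have density at most $\lambda$.
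\end{enumerate}
\end{observation}

The first property follows from $r_\cN(A\cap F)+r_{\cN/F}(A\setminus F)\le r_\cN(A)$. The second follows from $y(A)=y(A\cup F)-y(F)$ for $A$ disjoint from $F$.

For a BPMI instance and $y\in\mathbb{R}^E_{\ge0}$, define
$$\|y\|=\max\Big\{\rho_{\cM_1}(y),~\rho_{\cM_2}(y),~\sum_{e\in E}s(e)y_e\Big\}.$$
This function is also monotone and subadditive, and $\|y\|\le y(E)$. Every configuration $S$ has $\|\one_S\|\le1$, and hence $\|\one\|\le\LP$.

\begin{lemma}
\label{lem:crude}
Any $A\subseteq E$ can be packed in polynomial time in at most $4\|\one_A\|+2$ bins.
\end{lemma}
\begin{proof}
Let $\kappa=\|\one_A\|$. By Edmonds' theorem, $A$ is a union of $\lceil\kappa\rceil$ independent sets in each matroid. The polynomial-time algorithm of~\cite{AMPSZ26} then partitions $A$ into $2\lceil\kappa\rceil$ common independent sets. Apply Next-Fit to each of them. A set of size $\sigma$ takes at most $2\sigma+1$ bins, for a total of at most $2\kappa+2\lceil\kappa\rceil$.
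\end{proof}

\section{The Algorithm}
\label{sec:alg}

Fix an instance $\cK$ and $\eps>0$ such that $\eps^{-1}\ge100$ is an integer. We use the parameters
$$\delta=\frac{\eps^3}{100},\qquad D=\frac1{\eps\delta},\qquad q=\frac{D}{\eps^2}=O(\eps^{-6}),\qquad Q=\frac{7q}{\eps}=O(\eps^{-7}),\qquad\eta=\frac1{q^2}.$$
The scheme has three subroutines. The first is proved in Appendix~\ref{sec:LP}, and the other two in Section~\ref{sec:round}.

\begin{lemma}
\label{lem:LP}
A solution of \eqref{eq:LP} of value at most $(1+\eps)\LP$ and support size $\poly(|\cK|)$ can be found in time $2^{O(\eps^{-3})}\cdot\poly(|\cK|)$.
\end{lemma}

The second subroutine rounds many choices at once while preserving many densities. Each {\em choice} has a finite set of {\em options}, and a probability $x_o$ for each option $o$. A {\em load} consists of a loopless matroid $\cN_j$, a vector $y^0_j\ge0$, and a vector $a_{j,o}$ with entries in $[0,1]$ for each option $o$. These vectors are indexed by the ground set of $\cN_j$.

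\begin{lemma}
\label{lem:select}
Suppose that for every option $o$, the vectors $a_{j,o}$ have at most $\Delta$ nonzero entries in total over all loads $j$. There is a polynomial-time algorithm \textnormal{\textsf{Select}} that picks one option of each choice so that, for all $j$,
$$\rho_{\cN_j}\Big(y_j^0+\sum_{o\text{ picked}}a_{j,o}\Big)\le\rho_{\cN_j}\Big(y_j^0+\sum_{o}x_o\,a_{j,o}\Big)+2\Delta.$$
\end{lemma}

\begin{lemma}
\label{lem:small}
Let $\cN_1,\cN_2$ be loopless matroids on $A$, and let $w:A\to[0,\delta]$. Suppose that $\rho_{\cN_1}(\one)$, $\rho_{\cN_2}(\one)$ and $w(A)$ are at most $\kappa$. There is an algorithm \textnormal{\textsf{PackSmall}}, polynomial in the input size and $\eps^{-1}$, that partitions $A$ into at most $(1+20\eps)\kappa+300\eps^{-4}$ common independent sets $T$, each with $w(T)\le1$.
\end{lemma}

Let $z$ be the solution given by Lemma~\ref{lem:LP}, and let $k=\sum_Sz_S$. We refer to $z_S$ as the {\em mass} of $S$. Our first step separates the items that must be placed individually from those that are small relative to the free space in their configurations. A similar eviction step appears in~\cite{DKS22}.

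\begin{lemma}
\label{lem:trim}
We can compute in polynomial time a set $X'\subseteq E$ with $|X'|\le\eps qk$, and masses $z'$ on configurations with total at most $k$, such that the following hold.
\begin{enumerate}
\item If $z'_S>0$ then $|S\cap X'|\le q$, and $s(e)\le\delta\cdot(1-s(S))$ for all $e\in S\setminus X'$.
\item The vector $u=\sum_Sz'_S\one_S$ satisfies $u\le\one$ and $\|\one-u\|\le3\eps k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Order each configuration by non-increasing size. Its {\em head} consists of its first $D$ items, or of all its items if there are fewer. Let $X'$ be the set of items that lie in the heads of configurations of total mass at least $\eps$. Then $|X'|\le Dk/\eps=\eps qk$.

Discard every $S$ with $|S\cap X'|>q$. As $\sum_Sz_S|S\cap X'|=|X'|$, the discarded mass is at most $\eps k$. Replace each remaining $S$ by $\eps^{-1}$ configurations of mass $\eps z_S$. The $j$th of them is obtained from $S$ by deleting the items in positions $(j-1)\delta^{-1}+1,\ldots,j\delta^{-1}$, as well as all head items outside $X'$.

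If an item $e\notin X'$ survives, then it lies beyond the head. Hence $\delta^{-1}$ items of size at least $s(e)$ were deleted, which proves the first property. Each of the two kinds of deletion reduces the coverage of any item by at most $\eps$. Together with the discarded mass, this gives $\|\one-u\|\le2\eps\|\one\|+\eps k\le3\eps k$.
\end{proof}

Next, we partition $X'$ into sets of nearly interchangeable items.

\begin{definition}
\label{def:generic}
A nonempty set $\tau\subseteq E$ is {\em generic in $\cM_i$} if every flat of $\cM_i$ of rank at most $Q$ either contains $\tau$ or contains at most $\eta|\tau|$ of its items. It is {\em generic} if it is generic in both matroids.
\end{definition}

\begin{lemma}
\label{lem:types}
In time $2^{O(\eps^{-7}\log\frac1\eps)}\cdot\poly(n)$ we can find $p=2^{O(\eps^{-14}\log\frac1\eps)}$ disjoint generic subsets of $X'$ that cover all but at most $|X'|/q$ of its items.
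\end{lemma}
\begin{proof}
Let $W=2Q/\eta$ and $\eta'=\eta/(2(W+1)^Q)$.

\begin{claim}
\label{cl:test}
Given $\tau\ne\emptyset$ and $i$, in time $(W+1)^Q\cdot\poly(n,\eps^{-1})$ we can either certify that $\tau$ is generic in $\cM_i$, or find a flat of $\cM_i$ of rank at most $Q$ that does not contain $\tau$ but contains at least $\eta'|\tau|$ of its items.
\end{claim}
\begin{proof}
If $r_i(\tau)=1$ then $\tau$ is generic in $\cM_i$. Otherwise, we build disjoint {\em packets} of $W$ items of $\tau$, one item at a time. A flat is {\em forbidden} if it is spanned by at most $Q$ items of the current packet and does not contain $\tau$. We add to the current packet any unused item that lies in no forbidden flat, and we open a new packet whenever the current one is complete. We stop when no item can be added.

Let $\tau'$ be the set of items outside the complete packets. Every item of $\tau'$ lies in one of the at most $(W+1)^Q$ forbidden flats. This includes the items of the current packet, because $r_i(\tau)\ge2$. If $|\tau'|\ge\eta|\tau|/2$, one of these flats is as required.

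Otherwise, consider a flat $F$ of rank at most $Q$ that does not contain $\tau$. It meets each complete packet in at most $Q$ items, since by construction the first $Q+1$ such items would be independent. Hence $|F\cap\tau|\le\eta|\tau|/2+Q|\tau|/W=\eta|\tau|$.
\end{proof}

Let $\tau$ be the set of items of $X'$ that are not yet covered. As long as Claim~\ref{cl:test} returns a flat $F$ for some $i$, replace $\tau$ by $\tau\cap F$. Such a step strictly decreases $r_i(\tau)$ and leaves it in $[Q]$, so there are at most $2Q$ steps. We end with a generic set that contains at least an $(\eta')^{2Q}$ fraction of the uncovered items. After $\lceil(\eta')^{-2Q}\ln q\rceil$ repetitions, at most $|X'|/q$ items are uncovered. The bounds follow from $\log(1/\eta')=O(Q\log\frac1\eps)$.
\end{proof}

We call these $p$ sets {\em types}, and we let $X$ be their union. Delete $X'\setminus X$ from all configurations, keeping the names $z'$ and $u$. The first property of Lemma~\ref{lem:trim} now holds with $X$ in place of $X'$, and $\|\one-u\|\le4\eps k$.

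We round the sizes within each type by fractional grouping~\cite{FL81,FKS21}. Let $\theta_\tau=|\tau|/q$, and note that $\sum_\tau\theta_\tau\le\eps k$. Scan the type $\tau$ by non-increasing size, and close a {\em group} $G$ as soon as $u(G)\ge\theta_\tau$. This partitions $\tau$ into at most $q+1$ groups, each with $u(G)<\theta_\tau+1$. If $G$ is not the last group of its type, then $u(G)\ge\theta_\tau$, and we denote the next group by $G^+$. Let $s^-(G)$ be the minimum size in $G$. Every item of $G^+$ has size at most $s^-(G)$.

The {\em pattern} of a configuration $S$ is the multiset of the groups of the items in $S\cap X$. Let $\Pi$ be the set of patterns that occur in the support of $z'$. Then
\begin{equation}
\label{eq:patterns}
|\Pi|\le\big((q+1)p+1\big)^q=2^{O(\eps^{-20}\log\frac1\eps)}.
\end{equation}
The members of a pattern are its {\em slots}. For $\pi\in\Pi$, let $k_\pi$ be the mass of the configurations with pattern $\pi$, and define
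$$b_\pi=1-\sum_{G\in\pi}s^-(G),\qquad y_\pi=\sum_{S\text{ has pattern }\pi}z'_S\,\one_{S\setminus X}.$$
For $e$ in the support of $y_\pi$, let $w_\pi(e)=s(e)/b_\pi$, where $0/0=0$. A configuration $S$ with pattern $\pi$ has $s(S\setminus X)\le1-s(S\cap X)\le b_\pi$. Therefore $\sum_ew_\pi(e)\,y_\pi(e)\le k_\pi$, and Lemma~\ref{lem:trim} gives $w_\pi\le\delta$.

The next definition captures the small items that are compatible with a pattern.

\begin{definition}
\label{def:derived}
Let $\tau_1,\ldots,\tau_{|\pi|}$ be the types that contain the slots of $\pi$. A subset $T$ of the support of $y_\pi$ is independent in $\cM_i^\pi$ if there are distinct items $a_h\in\tau_h$, $h\in[|\pi|]$, such that $T\cup\{a_1,\ldots,a_{|\pi|}\}\in\cI_i$. We call these items {\em witnesses}.
\end{definition}

To see that $\cM_i^\pi$ is a matroid, let $\cM_i$ induce a matroid on the slots and the support of $y_\pi$, where slot $h$ is represented from $\tau_h$ and each item represents itself. Since $\pi$ occurs, the set of slots is independent. Contracting it gives $\cM_i^\pi$. For each $S$ with pattern $\pi$ in the support of $z'$, the set $S\setminus X$ is independent in $\cM_i^\pi$. Hence $\cM_i^\pi$ is loopless and $\rho_{\cM_i^\pi}(y_\pi)\le k_\pi$.

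\begin{lemma}
\label{lem:assign}
We can partition $E$ in polynomial time into sets $A_\pi$ for $\pi\in\Pi$, {\em pools} $P_G\subseteq G$ for the groups that are not first in their type, and a set $Z$, such that the following hold.
\begin{enumerate}
\item $A_\pi$ lies in the support of $y_\pi$. Its densities in $\cM_1^\pi$ and $\cM_2^\pi$, and its weight $w_\pi(A_\pi)$, are at most $k_\pi+6$.
\item $|P_G|\le\theta_\tau+7$, where $\tau$ is the type that contains $G$.
\item $\|\one_Z\|\le5\eps k+p+6$.
\end{enumerate}
\end{lemma}
\begin{proof}
Make each item a choice. An item $e\notin X$ goes to $A_\pi$ with probability $y_\pi(e)$. An item $e$ in a group $G$ that is not first goes to $P_G$ with probability $u_e$. All the remaining probability goes to $Z$. The fractional vector of $Z$ is $\one-u$ plus the part of $u$ on the first groups. Its norm is at most $4\eps k+\sum_\tau(\theta_\tau+1)\le5\eps k+p$.

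Use three loads for each $A_\pi$, namely its two densities and its weight. Use one load for each pool, namely its cardinality. Use three loads for $Z$, namely the three terms of its norm. Now apply Lemma~\ref{lem:select} with $\Delta=3$.
\end{proof}

We run \textsf{PackSmall} on each $A_\pi$, with the matroids $\cM_1^\pi,\cM_2^\pi$ and the weights $w_\pi$. The resulting sets are the {\em partial bins} of pattern $\pi$. Each has size at most $b_\pi$. We add empty partial bins, if necessary, so that there are at least $k_\pi$ partial bins of pattern $\pi$. The total number of partial bins is
\begin{equation}
\label{eq:m}
m\le(1+20\eps)k+O(\eps^{-4})\cdot|\Pi|.
\end{equation}
It remains to fill the slots. A slot $G$ will receive an item from the pool of $G^+$.

\begin{lemma}
\label{lem:fill}
There is a polynomial-time algorithm \textnormal{\textsf{Fill}} that returns $m$ disjoint configurations. They cover all items of the partial bins except for a set $R$ with $\|\one_R\|\le\eps m+1$, and all but at most $2\eps k+7qp$ items of the pools.
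\end{lemma}
\begin{proof}
We process the partial bins one by one, and evict at most $2q$ items from each. Let $R$ be the set of items evicted so far. We maintain the invariant
\begin{equation}
\label{eq:invariant}
\rho_{\cM_i}(\one_R)\le\eps m+1\qquad\text{for }i=1,2.
\end{equation}
Let $T$ be the next partial bin, and let $\pi$ be its pattern. Note that $T\in\cI_1\cap\cI_2$ and $T\cap R=\emptyset$.

We first choose the items to protect. Let $Y_i\subseteq R$ maximize $|Y|-\eps m\cdot r_i(Y)$ over all $Y\subseteq R$; it is found by submodular minimization. The maximum is nonnegative, so $r_i(Y_i)\le|R|/(\eps m)\le2q/\eps$. Extend a basis of $Y_i$ to a basis of $Y_i\cup T$, and let $K_i$ be the set of items of $T$ that are left out. Then $|K_i|\le2q/\eps$, and $T\setminus K_i$ is independent in $\cM_i/Y_i$. Let $K_0$ consist of the $2q/\eps$ largest items of $T$, or of all of $T$ if it has fewer. The {\em protected} set is $K=K_0\cup K_1\cup K_2$. It satisfies $|K|+q\le Q$.

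As $K\subseteq T$ is independent in $\cM_i^\pi$, we can find witnesses $a^i_1,\ldots,a^i_{|\pi|}$ for $K$, separately for $i=1,2$. We now go over the slots, keeping $K$ together with the current witnesses of $\cM_i$ independent in $\cM_i$. Consider slot $h$, with group $G$ and type $\tau$. Let $F_i$ be the span in $\cM_i$ of $K$ and the current witnesses other than $a_h^i$. This flat has rank at most $Q$, and it misses $a^i_h\in\tau$. By genericity, $|F_i\cap\tau|\le\eta|\tau|$. There are two cases.
\begin{itemize}
\item If $G^+$ exists and its pool has more than $2\eta|\tau|$ items, remove from the pool an item $a\notin F_1\cup F_2$. Replace both $a_h^1$ and $a_h^2$ by $a$.
\item Otherwise, leave the slot empty and delete both witnesses.
\end{itemize}
At the end, the two sets of witnesses are the same set $L$. It satisfies $K\cup L\in\cI_1\cap\cI_2$, $|L|\le q$ and $s(L)\le1-b_\pi$.

For each $i$, extend $K\cup L$ to a basis of $T\cup L$ in $\cM_i$. This basis has at least $|T|$ items, so it omits at most $q$ items, all from $T\setminus K$. Let $V$ be the set of items omitted in at least one of the two matroids. Then $L\cup(T\setminus V)$ is a configuration. We output it and add $V$ to $R$.

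\begin{claim}
\label{cl:evict}
We have $s(V)\le\eps$, and \eqref{eq:invariant} holds for $R\cup V$.
\end{claim}
\begin{proof}
If $V\neq\emptyset$, then $K_0$ has $2q/\eps$ items, each at least as large as any of the at most $2q$ items of $V$. Thus $s(V)\le\eps\cdot s(K_0)\le\eps$.

Fix $i$, and let $r'$ be the rank function of $\cM_i/Y_i$. Take any $A\subseteq R\cup V$, and let $A'=A\setminus Y_i$. By the choice of $Y_i$, we have $|A'\cap R|\le\eps m\cdot r'(A')$. Since $V\subseteq T\setminus K_i$ is independent in $\cM_i/Y_i$, we have $|A'\cap V|\le r'(A')$. Applying \eqref{eq:invariant} to $A\cap Y_i\subseteq R$, we obtain
$$|A|\le(\eps m+1)\big(r_i(A\cap Y_i)+r'(A')\big)\le(\eps m+1)\cdot r_i(A).\qedhere$$
\end{proof}

By Claim~\ref{cl:evict}, the final set $R$ has $\|\one_R\|\le\eps m+1$.

Finally, consider the pool of a group $G^+$ in a type $\tau$. There are at least $k_\pi$ partial bins of each pattern $\pi$, so the number of slots with group $G$ is at least $u(G)\ge\theta_\tau$. If all these slots were filled, then at most $7$ items remain in the pool, by Lemma~\ref{lem:assign}. Otherwise at most $2\eta|\tau|$ items remain. Each type has at most $q$ pools. Hence the number of remaining pool items is at most $2\eta q|X|+7qp\le2\eps k+7qp$.
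\end{proof}

Algorithm~\ref{alg:scheme} summarizes the scheme.

\begin{algorithm}[h]
\caption{$\textsf{Pack}(\cK,\eps)$}
\label{alg:scheme}
Find a solution $z$ of the configuration LP (Lemma~\ref{lem:LP}), and compute $X'$ and $z'$ (Lemma~\ref{lem:trim}).

Compute the types (Lemma~\ref{lem:types}), the groups, and the patterns $\Pi$.

Use \textsf{Select} to partition $E$ into the sets $A_\pi$, the pools, and $Z$ (Lemma~\ref{lem:assign}).

\For{$\pi\in\Pi$}{Use \textsf{PackSmall} to partition $A_\pi$ into partial bins.}

Use \textsf{Fill} to turn the partial bins into configurations (Lemma~\ref{lem:fill}).

Pack all remaining items in new bins (Lemma~\ref{lem:crude}), and return all the bins.\label{step:last}
\end{algorithm}

\noindent{\bf Proof of Theorem~\ref{thm:main}:} By Lemmas~\ref{lem:assign} and~\ref{lem:fill}, the set packed in Step~\ref{step:last} has norm at most
$$(5\eps k+p+6)+(\eps m+1)+(2\eps k+7qp).$$
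By Lemma~\ref{lem:crude}, \eqref{eq:patterns} and \eqref{eq:m}, the total number of bins is at most $(1+O(\eps))k+2^{O(\eps^{-20}\log\frac1\eps)}$. Recall that $k\le(1+\eps)\LP$. The number of patterns is at most the support size of $z'$, which is $\poly(|\cK|,\eps^{-1})$. Hence the running time is dominated by Lemmas~\ref{lem:LP} and~\ref{lem:types}. Scaling $\eps$ by a constant proves the first statement.

For the second statement, let $\kappa=\|\one\|\le n$. By Lemma~\ref{lem:crude}, $\kappa\le\OPT\le4\kappa+2$. If $\kappa$ is below a suitable constant, use that lemma. Otherwise, apply the first statement with $\eps=\Theta(\log^{-1/21}\kappa)$. Then $2^{O(\eps^{-20}\log\frac1\eps)}=\kappa^{o(1)}$. Thus the running time is polynomial and the additive error is $O(\eps\cdot\OPT)$. \qed

\section{Correctness of \textsf{Select} and \textsf{PackSmall}}
\label{sec:round}

Both subroutines use iterative rounding, and both control densities by the following form of iterated refinement~\cite{LOSZ20}.

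Let $\cN$ be a loopless matroid, and let $y$ be a vector on its ground set that depends affinely on the variables and is nonnegative on their domain. Let $\lambda$ be the density of $y$ at the initial point. To {\em monitor} $y$, we keep a partition of the ground set into {\em blocks}, each carrying a loopless minor of $\cN$. Initially there is one block, and it is {\em active}. An active block with minor $\cN'$ imposes the constraints $y(F)\le\lambda\cdot r_{\cN'}(F)$ for all flats $F$ of $\cN'$. We allow two operations.
\begin{itemize}
\item If the constraint of a nonempty proper flat $F$ is tight, we {\em split} the block into the active blocks $\cN'|F$ and $\cN'/F$. By Observation~\ref{ob:split}, the current point remains feasible.
\item We may {\em release} a block, which removes its constraints.
\end{itemize}
When no split is possible, each active block has at most one nontrivial tight constraint, namely the constraint of the whole block.

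\begin{observation}
\label{ob:monitor}
Suppose that in each released block, the final $y$ exceeds its value at the time of release by a nonnegative vector of total at most $d$, or by less. Then the final $y$ has $\rho_\cN(y)\le\lambda+d$.
\end{observation}

Indeed, the final density in each block is at most $\lambda+d$, and Observation~\ref{ob:split} combines the blocks.

Submodular minimization separates over the constraints and finds tight flats. Hence a vertex of each polytope below can be found in polynomial time~\cite{GLS93}. The coefficients of these polytopes do not depend on the values of earlier fractional points, so their encoding length stays polynomial.

\begin{proof}[Proof of Lemma~\ref{lem:select}]
The variables are the probabilities $x_o\in[0,1]$, which sum to $1$ in each choice. Monitor every load. In each iteration, move to a vertex of the current polytope, freeze all integral variables, and split blocks as long as possible. An {\em incidence} of a block of load $j$ is a pair consisting of an unfrozen option $o$ and an element of the block on which $a_{j,o}$ is nonzero. Release every block that has at most $2\Delta$ incidences. By Observation~\ref{ob:monitor}, an integral point reached in this way has the required property.

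Suppose that no operation applies at a vertex with $N>0$ unfrozen variables. A choice that has an unfrozen option has at least two, so the choices contribute at most $N/2$ equations. There are at most $\Delta N$ incidences, so there are fewer than $N/2$ active blocks. Thus fewer than $N$ constraints are tight, which is impossible at a vertex. Therefore each iteration freezes, splits or releases something, and the number of iterations is polynomial.
\end{proof}

The next lemma rounds a point in the intersection of two matroid polytopes. These two matroids must be respected exactly, and their tight constraints may use up almost all the degrees of freedom. We show that this happens only along long alternating paths, which we can afford to cut.

\begin{lemma}
\label{lem:round}
Let $\cH_1,\cH_2$ be matroids on $A$, let $x^0\in P_{\cH_1}\cap P_{\cH_2}$, and let $\Lambda\ge1$ be an integer. For $j\in[\mu]$, let $\rho_j$ be the density of a loopless matroid on $A$, and let $w_j\in[0,1]^A$. Each $j$ is marked {\em in} or {\em out}. We can find in polynomial time a common independent set $I$ of $\cH_1,\cH_2$ such that
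\begin{align*}
\rho_j(w_j\circ\one_I)&\le\rho_j(w_j\circ x^0)+14\mu\Lambda&&\text{if $j$ is marked in},\\
\rho_j\big(w_j\circ(\one-\one_I)\big)&\le\rho_j\big(w_j\circ(\one-x^0)\big)+\rho_j(w_j)/\Lambda+14\mu\Lambda&&\text{if $j$ is marked out}.
\end{align*}
\end{lemma}
\begin{proof}
We maintain a vector $x\in[0,1]^A$, which starts as $x^0$. Each element is {\em live}, {\em frozen} or {\em buffered}. Initially all elements are live. The variables are the coordinates of the live elements. A frozen coordinate is $0$ or $1$, and a buffered coordinate is an affine function of two other coordinates. For each $j$ we monitor $w_j\circ x$ or $w_j\circ(\one-x)$, according to its mark.

For each $\cH_i$ we also keep disjoint {\em hard blocks} of live elements. Each carries a minor of $\cH_i$, and $x$ must lie in the matroid polytope of that minor. Initially there is one hard block, carrying $\cH_i$. A hard block is {\em tight} if its $x$-value equals its rank. A {\em link} is a tight hard block of two elements $e,f$ with fractional values. Such a block has rank one, and $x_e+x_f=1$.

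In each iteration we move to a vertex of the current polytope and apply the first of the following operations that is possible.
\begin{enumerate}
\item {\em Freeze} a live element $e$ with $x_e\in\{0,1\}$. In its hard blocks, delete $e$ if $x_e=0$ and contract $e$ if $x_e=1$.
\item {\em Split} an active block along a tight flat, or split a hard block along a nonempty proper tight subset into the restriction and the contraction.
\item {\em Release} an active block that has at most $12\mu\Lambda$ unsettled elements. An element is {\em unsettled} if it is live, or if it is buffered and its buffer has a live end.
\item {\em Cut} a sequence $e_0,\ldots,e_{\Lambda+1}$ of distinct live elements in which each two consecutive elements form a link.
\end{enumerate}
A cut removes these $\Lambda+1$ links from the hard blocks; we say that they are {\em retired}. The elements $e_1,\ldots,e_\Lambda$ become a {\em buffer}, with {\em ends} $e_0$ and $e_{\Lambda+1}$. For $0\le h\le\Lambda+1$, let $\alpha_h$ be $x_{e_0}$ if $h$ is even, and $1-x_{e_0}$ otherwise. Let $\beta_h$ be $x_{e_{\Lambda+1}}$ if $\Lambda+1-h$ is even, and $1-x_{e_{\Lambda+1}}$ otherwise. From now on,
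\begin{equation}
\label{eq:buffer}
x_{e_h}=\frac{(\Lambda-h+1)\,\alpha_h+(h-1)\,\beta_h}{\Lambda}\qquad\text{for }h\in[\Lambda].
\end{equation}
At the time of the cut $\alpha_h=\beta_h=x_{e_h}$, so $x$ does not change.

Links of the same matroid are disjoint. Hence an element that becomes buffered lies in one link of each matroid. An end has no hard block in one of the matroids, so it is never buffered later. All the operations keep the current point feasible, and they preserve the following invariant.
\begin{quote}
($*$) A set is independent in $\cH_1$ and $\cH_2$ if it agrees with the frozen values, is independent in every hard block, and contains at most one element of every retired link.
\end{quote}

\begin{claim}
\label{cl:progress}
If some element is live at a vertex, then one of the operations applies.
\end{claim}
\begin{proof}
Suppose not. Then all live values are fractional, and the only tight constraints belong to whole blocks. The links form a graph on the live elements. Its components are paths, possibly with a single element, and even cycles. Let $\nu>0$ be the number of components. Since no cut applies, each component has at most $\Lambda+1$ elements. The alternating $\pm1$ vectors of the components span a $\nu$-dimensional space of directions that keep all the links tight.

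Call a pair $(e,i)$ a {\em free side} if $e$ is live and lies in no link of $\cH_i$. A path has two free sides and a cycle has none, so there are at most $2\nu$ free sides. A tight hard block that is not a link has at least three elements, and thus it uses three free sides. There are therefore at most $2\nu/3$ such blocks.

Every buffer with a live end also uses its own free side, the side of the retired link at that end. So the number of unsettled elements is at most $(\Lambda+1)\nu+2\Lambda\nu\le4\Lambda\nu$. Each element lies in $\mu$ monitored blocks, and each active block has more than $12\mu\Lambda$ unsettled elements. Hence there are fewer than $\nu/3$ active blocks.

In total, fewer than $\nu$ tight constraints are not links. Some nonzero direction thus keeps all tight constraints tight, which is impossible at a vertex.
\end{proof}

After $O(\mu|A|)$ operations no element is live. Once a block is released, only its unsettled coordinates can change, each by at most $1$. By Observation~\ref{ob:monitor}, every monitored density has grown by at most $12\mu\Lambda$.

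We now decide where to cut. All the values $\alpha_h$ and $\beta_h$ are integral. A {\em position} $t\in[\Lambda]$ in a buffer gives $e_h$ the value $\alpha_h$ if $h<t$, the value $0$ if $h=t$, and the value $\beta_h$ if $h>t$. For any position, each retired link of the buffer has total value at most $1$. By ($*$), any choice of positions yields a common independent set.

By \eqref{eq:buffer}, a uniformly random position gives $e_h$ the expected value $x_{e_h}-\alpha_h/\Lambda$. This lies between $x_{e_h}-1/\Lambda$ and $x_{e_h}$. Compared with $x$, the expected vector therefore does not increase a density marked in, and it increases a density marked out by at most $\rho_j(w_j)/\Lambda$. Finally, apply Lemma~\ref{lem:select} with one choice per buffer, whose options are the positions. The frozen elements supply the vectors $y_j^0$, and $\Delta=\mu\Lambda$. This adds at most $2\mu\Lambda$ to each density.
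\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:small}]
We may assume $\kappa\le|A|$, as otherwise singletons suffice. Let $v=w/\delta\in[0,1]^A$, $\Lambda=\eps^{-2}$, and $\beta=1/((1+\eps)\delta)\ge1$. We remove common independent sets from $A$ in rounds, and maintain a number $\lambda$ such that the current set $A$ satisfies
\begin{equation}
\label{eq:lambda}
\rho_{\cN_1}(\one_A)\le\lambda,\qquad\rho_{\cN_2}(\one_A)\le\lambda,\qquad v(A)\le\beta\lambda.
\end{equation}
Initially $\lambda=(1+\eps)\kappa$.

Suppose that $\lambda\ge56\eps^{-4}$. Let $t=\lceil\eps\lambda\rceil\le2\eps\lambda$ and $\sigma=\lambda/t+6$. Apply Lemma~\ref{lem:select}, where each element chooses one of $t$ parts with equal probabilities, and each part has three loads: its two densities and its $v$-weight. As $\Delta=3$, we get a partition $A_1,\ldots,A_t$ of $A$ in which each part has densities at most $\sigma$ and $v$-weight at most $\beta\sigma$.

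Let $\cH_i$ be the direct sum of the matroids $\cN_i|A_a$ over $a\in[t]$. Then $x^0=\one/\sigma$ lies in $P_{\cH_1}\cap P_{\cH_2}$. Apply Lemma~\ref{lem:round} with $\mu=4$. The three quantities in \eqref{eq:lambda} are marked out. The fourth density is marked in; it uses the weights $v$ and the partition matroid that allows one element from each part.

We obtain $t$ common independent sets $I\cap A_a$ of $\cN_1,\cN_2$. Each of them satisfies
$$v(I\cap A_a)\le\beta+56\Lambda\le1/\delta,$$
where we used $\delta=\eps^3/100$. Thus $w(I\cap A_a)\le1$. Moreover, since $\beta\ge1$, the set $A\setminus I$ satisfies \eqref{eq:lambda} with $\lambda$ replaced by
$$\lambda-\frac\lambda\sigma+\frac\lambda\Lambda+56\Lambda\le\lambda-(1-12\eps)t+\eps t+\eps t=\lambda-(1-14\eps)t.$$
Here we used $\lambda/\sigma=t/(1+6t/\lambda)\ge(1-12\eps)t$. We remove $I$, and decrease $\lambda$ by $(1-14\eps)t$.

The rounds produce at most $(1+\eps)\kappa/(1-14\eps)\le(1+20\eps)\kappa$ sets. Once $\lambda<56\eps^{-4}$, we apply Lemma~\ref{lem:crude} to the remaining set, with sizes $w$. As $w(A)\le\lambda$, this takes at most $300\eps^{-4}$ further sets.
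\end{proof}

\section{The Lower Bound}
\label{sec:lower}

We use the $\Pi$-matroids of Doron-Arad, Kulik and Shachnai~\cite{DKS24}. They show that for any $r$ and $\alpha$, the following is a matroid on a set of distinct positive integers $[N]$: the independent sets are all sets of fewer than $r$ elements, all $r$-sets whose sum is not $\alpha$, and an arbitrary family of $r$-sets whose sum is $\alpha$.

\medskip
\noindent{\bf Proof of Theorem~\ref{thm:lower}:} Let $r$ be large and even, and let $\alpha=r(2r+1)/2$. Let $\cF$ be the family of $r$-subsets of $[2r]$ with sum $\alpha$. It is closed under complements. It contains every union of $r/2$ pairs $\{j,2r+1-j\}$, so $|\cF|\ge\binom r{r/2}$. Let $\cN_\emptyset$ be the $\Pi$-matroid on $[2r]$ in which no member of $\cF$ is independent. For $S\in\cF$, let $\cN_S$ be the one in which the only independent members of $\cF$ are $S$ and its complement.

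Fix $\xi$ with $2/\gamma<\xi<1$, and let $t=2^{\lceil r^\xi\rceil}$. Replace each $j\in[2r]$ by $t$ parallel copies, each of size $j/\alpha$. This gives instances $\cK_\emptyset$ and $\cK_S$ with $\cM_1=\cM_2$, of encoding length $2^{o(r)}$. The total size is $2t$. In $\cK_S$, we can use $t$ copies of $S$ and $t$ copies of its complement, so $\OPT=2t$.

Consider a packing of $\cK_S$ in $2t+d$ bins. Each bin has at most $r$ items, and there are $2rt$ items. Hence at most $dr$ bins have fewer than $r$ items. The total free space is $d$, and the free space in a bin is a multiple of $1/\alpha$. Hence at most $d\alpha$ bins are not full. If $d=O(t/\log^\gamma t)$, then
$$d(r+\alpha)=O\big(t\cdot r^{2-\xi\gamma}\big)=o(t).$$
So some bin is full and has $r$ items. It must be a copy of $S$ or of its complement.

Suppose that an algorithm as in the theorem exists. Fix its random bits and run it on $\cK_\emptyset$, stopping at its time bound $2^{o(r)}$. The sets that it queries or outputs as bins are copies of at most $2^{o(r)}$ members of $\cF$. If neither $S$ nor its complement is among them, then the run on $\cK_S$ is identical, and it fails. For a uniformly random $S\in\cF$, the success probability is therefore at most $2^{o(r)}/|\cF|=o(1)$. This is a contradiction. \qed

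\section{Discussion}
\label{sec:discussion}

We have shown that the configuration LP of bin packing with two arbitrary matroids has asymptotic integrality gap $1$, and that it can be rounded deterministically. The best additive error of a polynomial-time algorithm in the oracle model is $\OPT/\log^{\Theta(1)}\OPT$.

The exponents $1/21$ and $2$ in Theorems~\ref{thm:main} and~\ref{thm:lower} do not match. We did not try to optimize the former. The lower bound hides the useful configurations behind the oracle, so it says nothing about explicit matroids or about the integrality gap. In particular, an additive error of $\OPT^{1-\Omega(1)}$ may be possible for graphic or linear matroids.

Our scheme opens additional bins. It therefore does not give an approximation scheme for makespan minimization under a matroid constraint~\cite{BLRT26}, nor for multiple knapsack with a matroid~\cite{FKS21,DKS23a}. Generic sets may be useful for these problems as well. Another natural next case is that of bins that must be matchings in a general graph.

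\appendix
\section{Solving the Linear Program}
\label{sec:LP}

To prove Lemma~\ref{lem:LP} we need an EPTAS for budgeted matroid intersection whose dependence on $\eps$ is singly exponential. We derive one by the representative set method of~\cite{DKS23a,DKS23b}, with a branching rule in the spirit of~\cite{HW23}. We use the following result of Berger et al.~\cite{BBGS11}, also stated in~\cite{DKS23b}.

\begin{theorem}[\cite{BBGS11}]
\label{thm:BBGS}
There is a polynomial-time algorithm for budgeted matroid intersection whose profit is at least the optimum minus twice the largest profit of an element.
\end{theorem}

\begin{lemma}
\label{lem:pricing}
Given profits $c:E\to\mathbb{Q}_{\ge0}$, let $c^*$ be the maximum profit of a configuration. A configuration of profit at least $(1-4\eps)c^*$ can be found in time $2^{O(\eps^{-3})}$ times a polynomial in the input size.
\end{lemma}
\begin{proof}
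Assume $c^*>0$. Let $\alpha$ be the larger of $\max_ec(e)$ and the profit obtained from Theorem~\ref{thm:BBGS}. Then $\alpha\le c^*\le3\alpha$. Let $H=\{e\mid c(e)>\eps\alpha\}$, $h=3/\eps$ and $g=6/\eps^2$. Every configuration has at most $h$ items of $H$. Partition $H$ into $O(\eps^{-1}\log\frac1\eps)$ classes such that the profits within a class differ by a factor of at most $(1-\eps)^{-1}$.

For each class $C$ we run the following recursion, starting from $Y_1=Y_2=\emptyset$. Let $b$ be an item of minimum size in $C\setminus(\spn_1(Y_1)\cup\spn_2(Y_2))$, and stop if there is none. Mark $b$. For each $i$ with $|Y_i|<g$, recurse with $Y_i$ replaced by $Y_i+b$. The depth is at most $2g$. Hence the set $H^*$ of items marked in all classes has cardinality $2^{O(\eps^{-2})}$.

Let $G\in\cI_1\cap\cI_2$ with $|G|\le g$, and let $a\in G\cap C$. We claim that some marked $b\in C\setminus(G-a)$ has $s(b)\le s(a)$ and $G-a+b\in\cI_1\cap\cI_2$. Follow the recursion while keeping $Y_i\subseteq\spn_i(G-a)$ for both $i$. The item $a$ is always a candidate, so the marked item $b$ exists and has $s(b)\le s(a)$. If $b$ lies in neither $\spn_1(G-a)$ nor $\spn_2(G-a)$, we are done. If $b\in\spn_i(G-a)$, then $Y_i+b$ is an independent subset of a flat of rank less than $g$. So $|Y_i|<g$, and we follow that branch. As the depth is bounded, the claim follows.

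Let $S$ be an optimal configuration, and let $G$ consist of its $g$ most profitable items, or of all its items if there are fewer. Then $S\cap H\subseteq G$. Apply the claim to each item of $G\cap H$ in turn. We get a set $G'\in\cI_1\cap\cI_2$ with $G'\cap H\subseteq H^*$, $s(G')\le s(G)$ and $c(G')\ge(1-\eps)c(G)$.

The set $G'\cup(S\setminus G)$ has at most $h$ items outside $S$. For each matroid, we can therefore restore independence by deleting at most $h$ items of $S\setminus G$. Each of these items has profit at most $c^*/g$, so we lose at most $2hc^*/g=\eps c^*$. Thus there is a configuration of profit at least $(1-2\eps)c^*$ whose items in $H$ all lie in $H^*$.

Enumerate the $2^{O(\eps^{-3})}$ configurations $F\subseteq H^*$ with $|F|\le h$. For each of them, apply Theorem~\ref{thm:BBGS} to the items outside $H$, with the matroids $\cM_i/F$ and the budget $1-s(F)$, and add $F$ to the result. This loses at most $2\eps\alpha\le2\eps c^*$. Return the best configuration found.
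\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:LP}]
Since subsets of configurations are configurations, we may replace the equations in \eqref{eq:LP} by covering inequalities. The dual maximizes $c(E)$ over all $c\ge0$ such that $c(S)\le1$ for every configuration $S$. Lemma~\ref{lem:pricing}, applied with $\eps/8$, is a $(1-\eps/2)$-approximate separation oracle for the dual.

The ellipsoid method with such an oracle produces polynomially many configurations on which the covering program has value at most $\LP/(1-\eps/2)\le(1+\eps)\LP$~\cite{J03,KK82}. Solve this restricted program. Then delete each overcovered item from configurations until its coverage is exactly $1$. This splits at most one configuration per item, so the support remains polynomial.
\end{proof}

\end{document}
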